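\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{prop}{Proposition}
\newtheorem{corr}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem*{thm*}{Theorem}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Gp}{\mathbb{G}_{m+}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\SH}{\mathbf{SH}}
\newcommand{\Spc}{\mathrm{Spc}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\st}{\rightsquigarrow}

\title{Motivic Homotopy Theory and the Real Forms of Affine Space}
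\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a real variety whose complexification is an affine space. By Smith theory, $X(\RR)$ has the mod $2$ homology of a point. We show that there is no other restriction on its homotopy type: every finite mod $2$ acyclic complex, of any dimension and with any fundamental group, is homotopy equivalent to the real locus of such a variety. The variety can be chosen over $\QQ$ and split by $\QQ(i)$. This is an unstable and geometric counterpart of Bachmann's description of the $\rho$-inverted motivic stable homotopy category.

As applications we determine the groups which occur as $\pi_1(X(\RR))$, and we show that the real loci of a form of affine space over a number field can be prescribed independently at all real places.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A smooth variety $X$ over $\RR$ has two topological realisations, $X(\CC)$ and $X(\RR)$. Both depend only on its motivic homotopy type \cite{MV}. Bachmann \cite{Bac} identified the second one stably: real realisation induces an equivalence from $\SH(\RR)[\rho^{-1}]$ to the classical stable homotopy category. Once $2$ is inverted, this localisation is a direct factor of $\SH(\RR)$, and it is killed by base change to $\CC$. So all of odd-primary stable homotopy theory sits inside real motivic homotopy theory, and is invisible over $\CC$. Asok, Bachmann, Elmanto and Hopkins \cite{ABEH} have since described real realisation unstably in similar terms.

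These theorems are about objects of a homotopy category. One would like to know how much of the invisible part is carried by varieties. The strongest sense in which a variety can be invisible over $\CC$ is that $X_\CC$ is \emph{isomorphic} to $\A^n_\CC$. Then $X$ is called a \emph{real form of affine space}. Such forms are trivial for $n \le 2$ by a theorem of Kambayashi \cite{Kam}, and understanding them for larger $n$ is one of the problems in Kraft's list \cite{Kra}.

There is one evident constraint. The space $X(\RR)$ is the fixed set of an involution of $\CC^n$, so by Smith theory it is $\FF_2$-acyclic. For involutions of finite contractible complexes, Jones \cite{Jon} proved that nothing more can be said. We prove the same for polynomial antiholomorphic involutions of $\CC^n$.

\begin{thm*}[see Theorem \ref{thm:main} and Corollary \ref{corr:iff}]
A topological space is homotopy equivalent to $X(\RR)$ for some real form $X$ of some affine space if and only if it is homotopy equivalent to a finite complex $K$ with $\tilde H_*(K, \FF_2) = 0$.
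\end{thm*}

We stress that $\pi_1(K)$ is arbitrary. The stable theory suggests the statement, but cannot tell an integrally acyclic complex from a point. For fundamental groups the theorem reads as follows.

\begin{thm*}[see Corollary \ref{corr:pi1}]
A group $\pi$ is the fundamental group of the real locus of a real form of affine space if and only if it is finitely presented and $H_1(\pi, \FF_2) = H_2(\pi, \FF_2) = 0$.
\end{thm*}

The dimension of $X$ depends on $K$, and we make no attempt to keep it small. The idea of using the topology of real points to distinguish structures on affine spaces is due to Asanuma \cite{Asa99}, who obtained non-linearisable real $\Gm$-actions from knots. Smooth rational affine varieties with infinitely many real forms were found by Dubouloz, Freudenburg and Moser-Jauslin \cite{DFM}.

\paragraph{Overview of the proof.}
We work with a class of affine varieties which we call \emph{towers}. They are obtained from a point by passing to affine bundles and deleting subsets of codimension at least two. The first step is to show that, after multiplying a tower by $\A^1$, every polynomial homotopy into it is induced by a polynomial family of automorphisms. It follows that motivic homotopy classes of maps from smooth affine varieties to towers are represented by morphisms, and that homotopic morphisms differ by automorphisms.

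Next, given towers $V, Z$ and a morphism $\varphi\colon Z \times \Gm \to V$, we construct a family $P \to \A^1$ whose general fibre is stably $V$ and whose special fibre is stably $Z$. This resembles an affine modification \cite{KZ}, except that $\varphi$ may have poles at $0$, so that the centre lies at infinity. The poles allow us to kill homotopy classes of $V$, and so to attach cells. The variety $P$ is stably a tower again, and up to stable isomorphism it depends only on the homotopy class of $\varphi$.

Now let $K$ be $\FF_2$-acyclic. We realise $K$ as the fixed set of a $C_2$-complex which, with the action forgotten, is equivalent cell by cell to an equivariantly contractible one. Attaching the corresponding motivic cells gives real towers which are stably isomorphic over $\CC$ and have real points $J$ and $J \vee K$, for a certain auxiliary space $J$.

It remains to remove $J$. The product of a tower with a torus $T$ is a hypersurface in an affine space, one of whose real sides is contractible. Replacing this hypersurface by another real form of it gives a real form of affine space in which $J$ has been coned off. This leaves one copy of $K$ for each component of $T(\RR)$. A second replacement cancels all the copies but one.

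\paragraph{Overview of the article.}
Sections \ref{sec:motivic} and \ref{sec:affine} collect known facts. Section \ref{sec:towers} introduces towers, and Section \ref{sec:lifting} proves the lifting theorem. The families $P$ are studied in Section \ref{sec:modif} and used to attach cells in Section \ref{sec:cells}. The main theorem is proved in Section \ref{sec:main}. The last two sections contain the applications.

\paragraph{Notation.}
Throughout, $k$ is a field of characteristic zero. Varieties are smooth and geometrically integral. We write $X_f$ for the locus where a function $f$ is invertible. A \emph{stable isomorphism} $V \st V'$ is an isomorphism $V \times \A^a \cong V' \times \A^b$. A \emph{path} in $V$ over a ring $R$ is an element of $V(R[\tau])$. A polynomial is \emph{monic} if its leading coefficient is a unit. A \emph{rational local ring} is the localisation of some $k[x_1, \dots, x_n]$ at a prime.

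We denote the $\infty$-category of motivic spaces by $\Spc(k)$, and all pushouts are homotopy pushouts. The space $\Gm$ is pointed by $1$, and $\Gp$ has a disjoint base point.

\section{Recollections on Motivic Homotopy Theory}
\label{sec:motivic}

For a scheme $V$, let $\Sing V(X)$ be the simplicial set of morphisms $X \times \Delta^\bullet \to V$. We use the following criterion of Asok, Hoyois and Wendt \cite[Section 2.1]{AHW}.

\begin{prop} \label{prop:AHW}
Suppose that for every étale map $A \to A'$ of smooth $k$-algebras and every $f \in A$ with $A/f \cong A'/f$, the functor $\Sing V$ takes the square formed by $A, A_f, A', A'_f$ to a homotopy pullback. Then $\Sing V(X) \simeq \mathrm{Map}_{\Spc(k)}(X, V)$ for all smooth affine $X$.
\end{prop}

The following facts hold for pointed spaces, hence for pointed motivic spaces. The join of $X$ and $Y$ is $\Sigma X \wedge Y$. The suspension of a finite product is the wedge of the suspensions of the smash products of the non-empty subsets of its factors. Finally, the pushout of $\Gm \leftarrow \Gp \to S^0$ is contractible, so that for any $S$
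\begin{equation} \label{eq:pushout}
(S \wedge \Gm) \amalg_{S \wedge \Gp} S \simeq *.
\end{equation}

Let $k'/k$ be a quadratic extension. By Galois descent, a pointed finite $C_2$-complex $L$ gives a pointed motivic space $L^{tw}$, in which a free orbit of cells $D^n \times C_2$ is replaced by $D^n \times \Spec k'$. Over $k'$ it becomes the constant space underlying $L$. Real realisation along an embedding $k \subset \RR$ preserves colimits and finite products, and sends $\Gm$ to $S^0$. If the embedding does not extend to $k'$, it sends $L^{tw}$ to the fixed set of $L$.

\section{Recollections on Affine Geometry}
\label{sec:affine}

We begin with Quillen's device for clearing denominators \cite{Qui}.

\begin{lemm} \label{lemm:quillen}
Let $D$ be a domain which is finitely generated over a subring $R$, and let $0 \neq s \in R$. Let $\gamma(\tau)$ be an automorphism of $D_s[\tau]$ over $R_s[\tau]$ with $\gamma(0) = 1$. For $N \gg 0$, $\gamma(s^N\tau)$ is an automorphism of $D[\tau]$ which is the identity modulo $s$.
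\end{lemm}
\begin{proof}
For each generator $x$ of $D$ we have $\gamma(\tau)^{\pm 1}(x) - x \in \tau D_s[\tau]$.
\end{proof}

Let $S$ be an affine $k$-scheme of finite type and $R$ a local $k$-algebra. Call $x \in S(R)$ \emph{free} if it is the image of a point of $S(R_1)$ under a homomorphism $R_1 \to R$ from a rational local ring. The next lemma is a variant of the main step in Banecki's proof that smooth retract rational varieties are uniformly retract rational \cite{Ban}. The method goes back to Lindel \cite{Lin}.

\begin{lemm} \label{lemm:lindel}
Let $R$ be a local ring of a smooth $k$-scheme, with fraction field $L$. If $x \in S(R)$ is free over $L$, then it is free.
\end{lemm}
\begin{proof}
Embed $S$ in an affine space. There are a morphism $U/\Delta^l\colon \A^n_\Delta \to S$, where $U$ is a tuple of polynomials, and a point $c \in L^n$ with $\Delta(c) \neq 0$ which maps to $x$. Using a common denominator as a further coordinate, we may assume that $c \in R^n$. If $f = \Delta(c)$ is a unit we are done.

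Otherwise, Gabber's presentation lemma \cite[Theorem 3.1.1]{CTHK} gives a rational local ring $R_0$, an essentially étale local map $R_0 \to R$, and $f_0 \in R_0$ with $f_0 R = \sqrt{fR}$ and $R_0/f_0 \cong R/f_0$. By flatness $R_0/f_0^e \cong R/f_0^e$ for all $e$. Choose $c_0 \in R_0^n$ congruent to $c$ modulo $f^{l+2}$. Then $g = \Delta(c_0)$ generates $fR$. Moreover $U(c_0)$ is divisible by $g^l$ in $R$, hence in $R_0$ by faithful flatness.

Write $c = c_0 + g^{l+2}\epsilon$ with $\epsilon \in R^n$. Map $R_0[E_1, \dots, E_n]$ to $R$ by $E \mapsto \epsilon$, and let $R_1$ be its localisation at the preimage of the maximal ideal. Put $c_1 = c_0 + g^{l+2}E$. Then $\Delta(c_1)$ generates $gR_1$, and $g^l$ divides $U(c_1)$. So $U(c_1)/\Delta(c_1)^l$ is a point of $S(R_1)$, and it maps to $x$.
\end{proof}

We also use a theorem of Asanuma \cite[Theorem 3.4 and Corollary 3.5]{Asa87}.

\begin{thm} \label{thm:asanuma}
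Let $X \to B$ be a flat morphism of smooth affine varieties, all of whose fibres are affine spaces over the respective residue fields. Then $X \times \A^a$ is isomorphic over $B$ to a vector bundle, for some $a$.
\end{thm}

Finally, suppose that the total space of a vector bundle on $X$ is stably isomorphic to affine space. Then $X$ is a retract of an affine space, so the bundle is trivial by the Quillen--Suslin theorem \cite{Qui}. Hence $X$ is itself stably isomorphic to affine space.

\section{Towers}
\label{sec:towers}

A \emph{tower} is a closed subvariety $V \subset \A^e$ obtained from $\Spec k$ by finitely many steps of the following kind. Given $V$, choose $p = (p_1, \dots, p_r)$ in $\OO(V)[x_1, \dots, x_n]$ whose zero locus $Y$ has codimension at least two in every fibre of $V \times \A^n \to V$. (It may be empty.) Then pass to
\begin{equation} \label{eq:step}
V' = \{(v, x, u, w) \in V \times \A^n \times \A^r \times \A^1 : u \cdot p(v,x) = 1\}.
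\end{equation}
If $W$ is a tower then so is $W \times \A^1$, and we call a tower of this form \emph{stable}.

A \emph{chain} is a sequence $W_r \to \dots \to W_0 = \Spec k$ in which $W_{j+1} = A_j \setminus Y_j$, where $A_j \to W_j$ is a torsor under a vector bundle and $Y_j$ is closed of codimension at least two in each fibre. In \eqref{eq:step}, $V' \to (V \times \A^n) \setminus Y$ is a torsor under $\ker(p) \oplus \OO$. So a tower is the top of a chain whose torsors and bundles become trivial on every affine scheme.

The top of a chain has rational local rings. By homotopy invariance and localisation it has trivial Picard group, only constant units, and $K_0 = \ZZ$. If it is affine, its coordinate ring is therefore factorial and its vector bundles are stably trivial.

\begin{lemm} \label{lemm:towers}
\begin{enumerate}[(1)]
\item If the top of a chain is affine, it is stably isomorphic to a tower.
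\item A tower $V \subset \A^e$ has a principal open neighbourhood isomorphic to $V \times \Gm^c$, in which $V$ corresponds to $V \times \{1\}$.
\item If $I \subset k[y_1, \dots, y_e]$ is the ideal of a tower and $M \ge 1$, then $\Spec k[y, t, I/t^M]$ is isomorphic to a tower.
\end{enumerate}
\end{lemm}
\begin{proof}
(1) We construct towers $V_j$ with maps $V_j \to W_j$ which are composites of torsors under vector bundles. The pullback of $A_j$ to $V_j$ is a stably trivial vector bundle. So there is a map $V_j \times \A^n \to A_j$ of the same kind. Apply \eqref{eq:step} to equations for the preimage of $Y_j$ to obtain $V_{j+1}$. If $W_r$ is affine, then $V_r \to W_r$ is a composite of stably trivial vector bundles.

(2) Inside $V \times \A^{n+r+1}$, the locus $u \cdot p \neq 0$ is isomorphic to $V' \times \Gm$ by rescaling $u$. Now use induction.

(3) The scheme in question is given by the equations $u \cdot \tilde p - s t^M = 1$, one for each step. Here $\tilde p$ is a polynomial lift of $p$ and $s$ is a new variable. Starting from the $t$-line, these are steps \eqref{eq:step} for the tuples $(\tilde p, -t^M)$.
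\end{proof}

\section{Lifting Homotopies to Automorphisms}
\label{sec:lifting}

Let $V = W \times \A^1$ be a stable tower. Write $G(R)$ for the group of $R$-automorphisms of $V_R$.

\begin{thm} \label{thm:lifting}
Let $X$ be an affine variety, $Z \subset X$ a smooth closed subscheme, and $H\colon Z \times \A^1 \to V$ a morphism. There is $\gamma \in G(\OO(X)[\tau])$ with $\gamma(0) = 1$ and $H(\tau) = \gamma(\tau) H(0)$ on $Z$.
\end{thm}

The proof follows the outline of the theorems of Quillen, Suslin and Lindel. Elementary matrices are replaced by shears, as in the work of Gromov \cite{Gro} and Winkelmann \cite{Win} on complements of subsets of codimension two; see also \cite{AFKKZ}.

Call a path over $R$ \emph{liftable} if it lies in the $G(R[\tau])$-orbit of a constant path. It is then of the form $\gamma(\tau)H(0)$ with $\gamma(0) = 1$. Since $G$ contains all translations of the last coordinate, we need only consider paths in $W = W \times \{0\}$. Fix the chain $W = W_r \to \dots \to W_0$ given by the tower structure, omitting steps of relative dimension zero. Let $E_j$ be the vector bundle acting on $A_j$. The $W_j$ are quasi-affine, so the $E_j$ are generated by global sections.

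\begin{lemm} \label{lemm:patch}
Theorem \ref{thm:lifting} holds for $H$ if for each $z \in Z$ there is $\gamma_z \in G(\OO_{X,z}[\tau])$ with $H(\tau) = \gamma_z(\tau) H(0)$ over $\OO_{Z,z}$.
\end{lemm}
\begin{proof}
Spread out the $\gamma_z$ to elements $\gamma_1, \dots, \gamma_n$ defined over opens $X_{s_i}$ covering $Z$. By Lemma \ref{lemm:quillen}, for $N \gg 0$ the automorphisms $\theta_i(c, \sigma) = \gamma_i(c + s_i^N\sigma)\gamma_i(c)^{-1}$ are defined over $\OO(X)[c, \sigma]$. On $Z$, they carry $H(c)$ to $H(c + s_i^N\sigma)$. Choose $a_i$ with $\sum a_i s_i^N = 1$ on $Z$, and put $b_i = \sum_{l < i} a_l s_l^N$. Take $\gamma(\tau) = \theta_n(b_n\tau, a_n\tau) \cdots \theta_1(b_1\tau, a_1\tau)$.
\end{proof}

\begin{lemm} \label{lemm:flows}
\begin{enumerate}[(1)]
\item For each non-zero section $v$ of $E_j$ there are a locally nilpotent derivation $\delta$ of $\OO(W)$ and $0 \neq h \in \ker \delta$ such that $\exp(c\delta)$ moves the image in $A_j$ of a point $w$ by $c\,h(w)\,v$.
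\item For general $x_0 \in V(k)$ there are locally nilpotent derivations $\partial_1, \dots, \partial_d$ of $\OO(V)$ such that
\[ \sigma\colon \A^d \to V, \qquad a \mapsto \exp(a_d\partial_d) \cdots \exp(a_1\partial_1)x_0 \]
is an open immersion near $0$.
\end{enumerate}
\end{lemm}
\begin{proof}
(1) There is a non-empty open subset $S \times \A^1 \subset A_j$, with $S$ affine, on which translation along $v$ is translation of the second factor. Since $Y_j$ has codimension at least two, it does not dominate $S$. After shrinking $S$, the cylinder lies in $W_{j+1}$. Its preimage in $A_{j+1}$ is a cylinder $(S \times \A^n) \times \A^1$, and we repeat the argument. In the end we get an affine cylinder in $W$. As $\OO(W)$ is factorial, it is of the form $W_\lambda$, and the unit $\lambda$ is invariant under translation. If $\partial$ generates the translations, take $h = \lambda^N$ and $\delta = h\partial$ with $N \gg 0$.

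(2) Apply (1) to sections forming generic bases of $E_0, E_1, \dots$, in this order, and finish with translation of the last coordinate of $V$. Choose $x_0$ where these sections are bases and none of the functions $h$ vanishes. Then $a_1, a_2, \dots$ can be recovered successively from $\sigma(a)$ by functions regular near $x_0$.
\end{proof}

We now choose non-zero functions $f_j \in \OO(W_j)$ by descending induction, starting from $f_r = 1$. We have $\OO(W_{j+1}) = \OO(A_j)$. Let $F_j$ be a non-zero multiple of $f_{j+1}$ vanishing on $Y_j$. Choose a non-zero section $v_j$ of $E_j$ on which the part of $F_j$ of highest fibre degree does not vanish identically, and let $f_j$ be its value there. Thus
\begin{equation} \label{eq:leading}
F_j(a + cv_j) = c^m f_j + (\text{terms of lower degree in } c).
\end{equation}
Let $\delta_j$ and $h_j$ be attached to $v_j$ by Lemma \ref{lemm:flows}(1).

Let $R$ be a rational local ring. A \emph{tube} around a path $H$ in $W_j$ over $R$ is an open immersion $\iota\colon S \times \A^1 \to (W_j)_R \times \A^1$ over $\A^1_R$ with the following properties: $S \subset \A^n_R$ is an affine open containing the zero section, $\iota(0, \tau) = (H(\tau), \tau)$, and $f_j \circ \iota \in \OO(S)[\tau]$ is monic. The path in $W_0$ has a tube.

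\begin{lemm} \label{lemm:tubes}
\begin{enumerate}[(1)]
\item Let $H$ be a path in $A_j$ over $R$ whose image in $W_j$ has a tube. Let $c \in R[\tau]$ be monic of sufficiently large degree. If $H + cv_j$ avoids $Y_j$ over the closed point of $\Spec R$, then it is a path in $W_{j+1}$ and has a tube.
\item A path in $W$ which has a tube is liftable.
\end{enumerate}
\end{lemm}
\begin{proof}
(1) Trivialise $A_j$ over the given tube. We get an open immersion $\iota\colon S \times \A^n \times \A^1 \to (A_j)_R \times \A^1$, which we normalise to restrict to $H$ on the zero section. Put $\iota_c = \iota + cv_j$. By \eqref{eq:leading}, $F_j \circ \iota_c$ is monic in $\tau$ once $\deg c$ exceeds the degrees in $\tau$ of the lower coefficients. Then its factor $f_{j+1} \circ \iota_c$ is monic as well, and $\iota_c^{-1}(Y_j)$ is finite over $S \times \A^n$. Its image is closed and misses the closed point of the zero section. Restrict $\iota_c$ to an affine neighbourhood of that point in the complement. This neighbourhood contains the zero section because $R$ is local.

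(2) The ring $D = \OO(W) \otimes R[\tau]$ is factorial, so the image of the tube is $\Spec D_\lambda$ for some $\lambda$. As a unit on $S \times \A^1$, $\lambda$ lies in $\OO(S)^\times$. We normalise it to be $1$ on the zero section. Let $\partial$ be the derivative along $\A^1$ in the tube. For $N \gg 0$, $\lambda^N\partial$ is a locally nilpotent $R$-derivation of $D$. Identify $\Spec D$ with $V_R$. Then $\exp(s\lambda^N\partial)$ carries $(H(0), 0)$ to $(H(s), s)$.
\end{proof}

\begin{prop} \label{prop:local}
\begin{enumerate}[(1)]
\item If $R$ is a rational local ring, any two points of $W(R)$ are joined by a liftable path. In particular $G(R)$ acts transitively on $V(R)$.
\item Every path over a rational local ring is liftable.
\item Every path over a local ring of a smooth $k$-scheme is pulled back from a path over a rational local ring.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Suppose that the images of the two points in $W_j$ are joined by a path with a tube. Trivialise $A_j$ over the tube and lift the path to a path $H$ with the required values at $0$ and $1$. Consider
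\[ H + \tau(\tau - 1)b + \tau^M(\tau - 1)v_j, \qquad b \in k^n. \]
The degree bound in Lemma \ref{lemm:tubes}(1) can be taken independent of $b$, and we fix $M$ above it. Over the closed point of $\Spec R$, the pullback of $Y_j$ to $\A^n \times \A^1$ has dimension at most $n-1$, and our paths avoid it at $\tau = 0, 1$. So for general $b$ they avoid it altogether. By induction we obtain a path in $W$ with a tube, and Lemma \ref{lemm:tubes}(2) applies.

(2) We proceed in three steps.

\emph{Step 1.} Put $g_r = 1$ and $g_j = h_j \cdot \delta_j^m(g_{j+1})$, where $m$ is maximal with $\delta_j^m(g_{j+1}) \neq 0$. We claim that a path $H$ in $W$ is liftable if $g_0(H)$ is monic.

Suppose that $g_j(H)$ is monic and that the image of $H$ in $W_j$ has a tube. Then both factors of $g_j(H)$ are monic. Put $H' = \exp(\tau^M\delta_j)H$. For $M \gg 0$ the polynomial
\[ g_{j+1}(H') = \sum_i \tau^{Mi}\,(\delta_j^i g_{j+1})(H)/i! \]
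is monic. The images of $H'$ and $H$ in $A_j$ differ by $\tau^M h_j(H) v_j$. So for $M \gg 0$ the image of $H'$ in $W_{j+1}$ has a tube, by Lemma \ref{lemm:tubes}(1). After $r$ such moves, Lemma \ref{lemm:tubes}(2) proves the claim.

\emph{Step 2.} Fix $w_0 \in W(k)$ with $g_0(w_0) \neq 0$. We claim that every $H \in W(k[x_1, \dots, x_n])$ lies in the orbit of $w_0$. By (1) we may assume that $H(0) = w_0$, so that $g_0(H) \neq 0$. After a linear change of variables, $g_0(H)$ is monic in $x_n$. By step 1 and Lemma \ref{lemm:patch}, $H$ lies in the orbit of $H|_{x_n = 0}$. Now use induction on $n$.

\emph{Step 3.} We conclude by a substitution as in \cite{Roi}. Let $H$ be a path over $k[x]_{\mathfrak p}$. By (1) we may assume that $H(0) = w_0$. For some $s \notin \mathfrak p$, the path $H(s\tau)$ is defined over $k[x]$. Apply step 2 and substitute $\tau/s$ for $\tau$.

(3) Paths of bounded degree are the points of an affine scheme of finite type. By Lemma \ref{lemm:lindel} it is enough to treat a path $H$ in $W$ over a field $L$. The point $H(0)$ comes from a local ring of $W$, which is rational. Using (1) over that ring, we may assume that $H(0) = w_0$. (Two rational local rings mapping to $L$ can be combined by localising their tensor product.) Then $g_0(H)$ is monic.

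Perform the moves of step 1. We show by induction that, after $j$ moves, the image of the path in $W_j$ lifts to a path with a tube along a local homomorphism $R \to L$, with $R$ rational. Assume this for $j$. After adjoining variables to $R$ and localising, we can lift the image of the path in $A_j$, and we can lift $h_j(H)$ to a monic polynomial. For $M \gg 0$, Lemma \ref{lemm:tubes}(1) gives the assertion for $j+1$. In the end the moved path lifts to $R$. The moves are defined over $k[\tau]$, so $H$ lifts too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lifting}]
Let $z \in Z$. By Proposition \ref{prop:local}, the path $H$ over $\OO_{Z,z}$ is pulled back from a liftable path along some $R \to \OO_{Z,z}$ with $R$ rational. This homomorphism lifts to $\OO_{X,z}$. Apply Lemma \ref{lemm:patch}.
\end{proof}

\begin{corr} \label{corr:naive}
Let $V$ be a stable tower and $X$ smooth and affine. Then $\Sing V(X)$ is a Kan complex equivalent to $\mathrm{Map}_{\Spc(k)}(X, V)$.
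\end{corr}
\begin{proof}
The proof of Theorem \ref{thm:lifting} only uses that $X$ is smooth, affine and connected, and we may assume this. Let $\Gamma$ be the identity component of the simplicial group $G(\OO(X \times \Delta^\bullet))$, and let $Z \subset X$ be smooth and closed. Applying Theorem \ref{thm:lifting} one coordinate at a time shows that each connected component of $\Sing V(Z)$ is a single $\Gamma$-orbit. Hence $\Sing V(Z)$ is Kan. Moreover $\Sing V(X) \to \Sing V(Z)$ is a Kan fibration, since on each component it has the form $\Gamma/\Gamma_1 \to \Gamma/\Gamma_2$.

Let $A \to A'$ and $f$ be as in Proposition \ref{prop:AHW}. We may assume that $A$ is a domain and $f \neq 0$. Choose generators $\xi = (\xi_1, \dots, \xi_m)$ of $A'$ over $A$, and factor $A_f \to A'_f$ through the surjection from $A_f[y]$ given by $y \mapsto \xi$. On $\Sing V$ this is an equivalence followed by a fibration. So the homotopy pullback is $\Sing V(D)$, where
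\[ D = A_f[y] \times_{A'_f} A' = \{g \in A_f[y] : g(\xi) \in A'\}. \]
Choose $\xi_N \in A^m$ congruent to $\xi$ modulo $f^N$. The rings $D_N = A[(y - \xi_N)/f^N]$ form an increasing sequence in $D$. If $g \in D$ and $N \gg 0$, then $g - g(\xi_N) \in D_N$ and $g(\xi_N) \in A_f \times_{A'_f} A' = A$. Thus $D$ is the union of the $D_N$. These are polynomial rings over $A$, so $\Sing V(A) \simeq \Sing V(D)$, and Proposition \ref{prop:AHW} applies.
\end{proof}

We will also need to prescribe first derivatives.

\begin{lemm} \label{lemm:whitehead}
Let $V$ be a stable tower and $Z \subset X$ a closed embedding of affine varieties. Let $\varphi\colon Z \to V$ be a morphism, with a trivialisation $\varphi^*T_V \cong \OO_Z^d$, and let $g \in GL_d(\OO(Z))$. There is an automorphism $\epsilon(\tau)$ of $V \times \A^d$ over $\OO(X)[\tau]$ such that $\epsilon(0) = 1$, each $\epsilon(\tau)$ fixes the section $(\varphi, 0)$ over $Z$, and $\epsilon(1)$ has derivative $g^{-1} \oplus g$ along this section.
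\end{lemm}
\begin{proof}
By Whitehead's lemma, $g^{-1} \oplus g$ is a product of unipotent block triangular matrices, so it suffices to realise those. For lower triangular ones use $(v, z) \mapsto (v, z + \tau L(v))$, where the functions $L$ on $V \times X$ vanish along the graph of $\varphi$ and have the required differentials.

For upper triangular ones, consider the velocities at $s = 0$ of the paths $\theta(s)\varphi$, where $\theta \in G(\OO(Z)[s])$ and $\theta(0) = 1$. By composing and rescaling, they form a submodule of $\varphi^*T_V$. Locally on $Z$ we have $\varphi = \gamma x_0$, by Proposition \ref{prop:local}(1) applied to the local rings of $V$. The flows $\gamma\exp(s\partial_i)\gamma^{-1}$ from Lemma \ref{lemm:flows}(2), together with Lemma \ref{lemm:quillen}, show that the submodule is everything. By Theorem \ref{thm:lifting}, each such path is also induced by some $\theta$ defined over $\OO(X)[s]$. Now use $(v, z) \mapsto (\theta_1(\tau z_1) \cdots \theta_d(\tau z_d)v, z)$.
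\end{proof}

\section{Modifications with Centre at Infinity}
\label{sec:modif}

Fix a split torus $T$, possibly trivial. The \emph{data} for this section are:
\begin{itemize}
\item a stable tower $V$, of dimension $d$;
\item a closed subvariety $Z \subset T \times \A^m$ with ideal $I$, and a retraction $r\colon (T \times \A^m)_\lambda \to Z$ for some $\lambda \in 1 + I$;
\item a morphism $\varphi\colon Z \times \Gm \to V$.
\end{itemize}
Any affine variety over $T$ which is a retract of an open subset of affine space admits such an embedding and retraction. When $Z$ is a tower and $T$ is trivial we use those of Lemma \ref{lemm:towers}(2). We write $t$ for the coordinate on $\Gm \subset \A^1$. The construction depends on an integer $N$, which is always taken sufficiently large.

\paragraph{The cap.}
We first extend $V \times Z \times \Gm$ to a smooth affine scheme $C$ over $Z \times \A^1$, keeping over $t = 0$ only a small disc around $\varphi$. We proceed along the steps \eqref{eq:step}, and maintain the following estimate:
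\begin{equation} \label{eq:estimate}
\text{for each } f \in \OO(V) \text{ there is } c \text{, independent of } N \text{, with } f - f(\varphi) \in t^{N-c}\OO(C).
\end{equation}
For $V = \Spec k$ put $C = Z \times \A^1$. Suppose that $C$ has been constructed for $V$, and let $\varphi = (\varphi^v, \varphi^x, \varphi^u, \varphi^w)$ be a map to $V'$. Identify $C \times \A^n$ with $V \times \A^n \times Z \times \Gm$ over $t \neq 0$, by $x = \varphi^x + t^N a$. By \eqref{eq:estimate} the function $e = \varphi^u \cdot p(v,x)$ is regular on $C \times \A^n$ and congruent to $1$ modulo $t$. So the subset $Y' = \{t \neq 0,\ p = 0\}$ is closed. Its complement is covered by $\{t \neq 0,\ p \neq 0\}$ and $\{e \neq 0\}$.

Over the first of these sets take $V' \times Z \times \Gm$. Over their intersection, $\tilde u = u + w\varphi^u$ is a system of affine fibre coordinates, since $w = (\tilde u \cdot p - 1)/e$. Over the second set take the trivial bundle with coordinates $t^{-N}(\tilde u - \tilde u(\varphi))$. The result $C'$ is a torsor under a vector bundle on $(C \times \A^n) \setminus Y'$. It is affine, because $C' \to C \times \A^n$ is affine over $\{t \neq 0\}$ and over $\{e \neq 0\}$. The formula for $w$ gives \eqref{eq:estimate} for $C'$.

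The functions $x - \varphi^x$ and $\tilde u - \tilde u(\varphi)$ from all the steps form a tuple $\ell = (\ell_1, \dots, \ell_d)$. It identifies a neighbourhood of the graph of $\varphi$ with a neighbourhood of the zero section in $\A^d \times Z \times \Gm$. Likewise $t^{-N}\ell$ identifies a neighbourhood of $\{t = 0\}$ in $C$ with a neighbourhood of $\{t = 0\}$ in $\A^d \times Z \times \A^1$. The graph of $\varphi$ extends to a section $Z \times \A^1 \to C$.

\paragraph{The family $P$.}
Let $\Sigma = \Spec \OO(T \times \A^m)[t, I/t^{2N}]$. This is a base change of the deformation to the normal bundle. So it is smooth over $\A^1$, we have $\Sigma_t = T \times \A^m \times \Gm$, the special fibre is the normal bundle of $Z$, and $\Sigma = \Sigma_t \cup \Sigma_\lambda$. The retraction gives a map $\Sigma_\lambda \to Z \times \A^1$. We define
\[ P = P(V, Z, \varphi) = (V \times \Sigma_t) \cup (C \times_{Z \times \A^1} \Sigma_\lambda), \]
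where the two parts are glued along $V \times \Sigma_{\lambda t}$. Then $P$ is affine and smooth over $\A^1$, and $P_t = V \times T \times \A^m \times \Gm$. Its special fibre is an iterated affine bundle over $Z$. There is a map $Z \times \A^1 \to P$ which extends the graph of $\varphi$ and is a section of this bundle at $t = 0$.

Two observations will be used below. First, the special fibre is irreducible, so $\OO(P) = \{f \in \OO(P_t) : \nu(f) \ge 0\}$ for the corresponding valuation $\nu$. This is the Gauss extension, in the variables $t^{-N}\ell$, of the $t$-adic valuation of $k(\Sigma)$. Second, let $f$ be a function, independent of $N$, which is regular along the graph of $\varphi$ in $P_t$ and lies there in the ideal $I + (\ell)^2$. Then for $N \gg 0$
\begin{equation} \label{eq:small}
f \text{ is divisible by } t^{N+1} \text{ near the special fibre of } P.
\end{equation}
Indeed, write $f$ as a quotient of elements of $\OO(T \times \A^m)[t^{\pm 1}, \ell]$, with numerator in $I + (\ell)^2$ and denominator in $1 + I + (\ell)$. Only finitely many powers of $t^{-1}$ occur, while $I$ is divisible by $t^{2N}$ and $\ell$ by $t^N$. The same holds on $C$, over an affine open subset of $Z$, and with a further polynomial variable $\tau$.

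Call the data \emph{pointed} if $T$ is trivial, $Z$ is a tower, and $\varphi$ comes from a pointed map $Z \wedge \Gp \to V$ in $\Spc(k)$.

\begin{prop} \label{prop:type}
For pointed data and $N \gg 0$, the variety $P$ is stably isomorphic to a tower, and the maps $P_t \to P \leftarrow Z \times \A^1$ induce an equivalence
\[ (V \times \Gm) \amalg_{Z \times \Gm} Z \simeq P. \]
Here $Z \times \Gm$ maps to $V \times \Gm$ by $(\varphi, t)$.
\end{prop}
\begin{proof}
By Lemma \ref{lemm:towers}(3), $\Sigma$ is a tower. By construction $P \to \Sigma$ prolongs its chain, so the first claim follows from Lemma \ref{lemm:towers}(1).

We next show that $C \simeq C_t \amalg_{Z \times \Gm} (Z \times \A^1)$. By Proposition \ref{prop:local}(1), $Z$ has a finite cover by affine opens $Z_i$ whose inclusions are null-homotopic. Hence $\varphi$ is null-homotopic on $Z_i \times \Gm$. By Corollary \ref{corr:naive} and Theorem \ref{thm:lifting}, it equals $\gamma x_0$ there, with $\gamma \in G(\OO(Z_i \times \Gm))$. Let $\sigma$ be as in Lemma \ref{lemm:flows}(2). The formula
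\[ h(v, \tau) = \gamma\,\sigma\big(\tau \cdot \sigma^{-1}(\gamma^{-1}v)\big) \]
defines a homotopy on a principal neighbourhood $\{\omega \neq 0\}$ of the graph, where $\omega(\varphi) = 1$. It runs from the projection onto the graph to the inclusion, and it is stationary on the graph. By the chain rule, $\ell(h) \equiv \tau\ell$ modulo $(\ell)^2$.

By \eqref{eq:estimate}, $O = \{\omega \neq 0\}$ is an open neighbourhood of the special fibre of $C$ over $Z_i$. By \eqref{eq:small}, $t^{-N}\ell(h)$ is regular near $t = 0$, so $h$ extends to a map $O \times \A^1 \to C$ over $Z_i \times \A^1$. Thus, among maps of pairs to $(C, C_t)$, the section $(Z_i \times \A^1, Z_i \times \Gm)$ is a retract of $(O, O_t)$. Over $Z_i$ we have $C = C_t \amalg_{O_t} O$ by Zariski descent, and a retract of an equivalence is an equivalence. This proves the claim over $Z_i$, and by the same argument over every smooth scheme mapping to $Z_i \times \A^1$. By Zariski descent it holds over $Z \times \A^1$, and also over $\Sigma_\lambda$.

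It follows that
\[ P \simeq (V \times \Sigma_t) \amalg_{\Sigma_{\lambda t}} \Sigma_\lambda \simeq (V \times \Gm) \amalg_{\Sigma_{\lambda t}} \Sigma_\lambda. \]
By Lemma \ref{lemm:towers}(2), $\Sigma_\lambda$ is an open subscheme of $Z \times \A^1 \times \A^c$ containing the fibre $t = 0$. The map $\Sigma_{\lambda t} \to V \times \Gm$ factors through the projection to $Z \times \Gm$. By Zariski descent we may therefore replace $(\Sigma_\lambda, \Sigma_{\lambda t})$ by $(Z \times \A^1 \times \A^c, Z \times \Gm \times \A^c)$. This concludes the proof.
\end{proof}

\paragraph{Gluing $P$ into a variety.}
Let $B$ be an affine variety with a function $t\colon B \to \A^1$, together with a trivialisation $B|_\Omega \cong V \times T \times \Omega$ over an open set $\Omega \subset \A^1$ containing $0$. We put
\[ B[P] = (B_t \times \A^m) \cup P|_\Omega. \]
This is a smooth variety. It is affine, because $t$ is an affine morphism over $\Gm$ and over $\Omega$.

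\begin{lemm} \label{lemm:real}
Let $k \subset \RR$. Then $B[P](\RR)$ is the homotopy pushout of
\[ B(\RR)_{t<0} \leftarrow Z(\RR) \to B(\RR)_{t>0}, \]
where the maps are given by $Z \to T$ and $\varphi(-, t)$, for small negative and small positive $t$.
\end{lemm}
\begin{proof}
The sets $t \le 0$ and $t \ge 0$ in $B[P](\RR)$ are manifolds with common boundary $t = 0$, and are homotopy equivalent to their interiors. The map $Z \times \A^1 \to P$ gives an equivalence from $Z(\RR)$ to the boundary, together with homotopies to the two stated maps.
\end{proof}

The next result is where homotopies turn into isomorphisms.

\begin{prop} \label{prop:invariance}
Let $(V, Z, \varphi)$ and $(V', Z', \varphi')$ be two sets of data for the same torus $T$, with associated families $P$ and $P'$. Suppose given stable isomorphisms $a\colon V \st V'$ and $b\colon Z \st Z'$, the latter over $T$, and a homotopy $H$ in $\Spc(k)$ from $a\varphi$ to $\varphi'(b \times \id)$. For $N \gg 0$ the following hold.
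\begin{enumerate}[(1)]
\item If the data are pointed, there is a stable isomorphism $P \st P'$ over $\A^1$ which induces the map of pushouts determined by $a$, $b$ and $H$.
\item If $V = V'$ and $a = \id$, then for each $B$ as above, the total space of some vector bundle on $B[P]$ is stably isomorphic to $B[P']$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1.} We may replace $(V, \varphi, B)$ by $(V \times \A^1, (\varphi, 0), B \times \A^1)$. We may also replace $Z$ by $Z \times \A^1$ or by $Z \times \{0\}$ inside $T \times \A^{m+1}$. Each of these changes multiplies $P$ and $B[P]$ by $\A^1$. So we may assume that $a$ and $b$ are isomorphisms, that $Z \subset T \times \A^m \times 0$, and that $Z' \subset T \times 0 \times \A^{m'}$.

Extend the components of $b$ and $b^{-1}$ to functions $\beta, \beta'$ on $T \times \A^m$ and $T \times \A^{m'}$. The composite of the shears $(y, y') \mapsto (y, y' + \beta(y))$ and $(y, y') \mapsto (y - \beta'(y'), y')$ restricts to $b$. It is joined to the identity by a polynomial family of automorphisms over $T$. Using it and $a$, we identify $Z$ with $Z'$ and $V$ with $V'$. Then $\Sigma = \Sigma'$ and $P_t = P'_t$, although the retractions and the coordinates $\ell, \ell'$ may differ. Write $X = \Sigma_t$. It contains $Z \times \Gm$ as a closed subvariety.

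\emph{Step 2.} By Corollary \ref{corr:naive}, $H$ is represented by a path from $\varphi$ to $\varphi'$. Lift it to $\gamma \in G(\OO(X)[\tau])$ by Theorem \ref{thm:lifting}. Let $g \in GL_d(\OO(Z \times \Gm))$ be the derivative of $\gamma(1)$ along $\varphi$, in the coordinates $\ell$ and $\ell'$. Choose $\epsilon$ as in Lemma \ref{lemm:whitehead}, and put $\Gamma(\tau) = (\gamma(\tau) \times \id)\,\epsilon(\tau)$. This is a family of automorphisms of $V \times \A^d \times X$ over $X$, with $\Gamma(0) = 1$. It does not depend on $N$. It moves the section $(\varphi, 0)$ to $(\varphi', 0)$ along $H$, and $\Gamma(1)$ has derivative $1 \oplus g$ there.

Let $z$ be the coordinates on $\A^d$. Put $\xi = (\ell, gz)$ and $\xi' = (\ell', z)$, where $g$ is extended to $X_\lambda$ by the retraction. Let $E \to P$ be the vector bundle with coordinates $z$ over $t \neq 0$ and $t^{-N}gz$ over $\lambda \neq 0$. Let $E' = P' \times \A^d$, with coordinates $t^{-N}z$. The special fibres of $E$ and $E'$ correspond to the Gauss valuations $\nu$ and $\nu'$ in the variables $t^{-N}\xi$ and $t^{-N}\xi'$.

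By construction, $\xi' \circ \Gamma(1) - \xi$ lies in $I + (\xi)^2$ along the section. As in \eqref{eq:small}, for $N \gg 0$ the tuples $t^{-N}\xi' \circ \Gamma(1)$ and $t^{-N}\xi$ therefore have the same residues at $\nu$. These residues are algebraically independent over the residue field of $k(\Sigma)$, and this property characterises a Gauss valuation. So $\Gamma(1)$ carries $\nu$ to $\nu'$. It thus extends to an isomorphism $E \cong E'$.

\emph{Step 3.} In case (1), $E$ is stably trivial by Proposition \ref{prop:type}, so we have a stable isomorphism $P \st P'$ over $\A^1$. It is compatible with the maps from $Z \times \A^1$. Over $t \neq 0$ it is joined to the identity by $\Gamma$, and this homotopy restricts to $H$ on $Z \times \Gm$. Hence it induces the stated map of pushouts.

In case (2), incorporate the family from step 1 into $\Gamma$. Then $\Gamma(\tau)$ is a family of automorphisms of $E_t = E'_t$ over $\Gm$, with $\Gamma(0) = 1$, and $\Gamma(1)$ extends to $E \cong E'$. Write $\Omega = \A^1_c$, where $c \in k[t]$ and $c(0) \neq 0$. Choose $\kappa \in k[t]$ divisible by a high power of $c$ and congruent to $1$ modulo a high power of $t$. By Lemma \ref{lemm:quillen}, the restriction of $\Gamma(\kappa)$ over $\Omega$ extends to an automorphism of the product of $B_t$ with the affine space factors. On any given function, $\Gamma(\kappa)^{\pm 1}$ and $\Gamma(1)^{\pm 1}$ differ by $\kappa - 1$ times a function whose order of pole at $t = 0$ is bounded independently of $\kappa$. Applying this to generators of $\OO(E)$ and $\OO(E')$ shows that $\Gamma(\kappa)$ also extends to $E \cong E'$. The two extensions glue, and this proves (2).
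\end{proof}

\begin{corr} \label{corr:trivial}
Let $b\colon Z \st V \times T$ be a stable isomorphism over $T$. Suppose that $\varphi$ is homotopic to the composite $Z \times \Gm \to Z \to V$ induced by $b$. For $N \gg 0$ the following hold.
\begin{enumerate}[(1)]
\item If the data are pointed, there is a stable isomorphism $P \st V \times \A^1$ over $\A^1$ whose restriction to $P_t$ is homotopic to the projection.
\item If $B$ is stably isomorphic to affine space, then so is $B[P]$.
\end{enumerate}
\end{corr}
\begin{proof}
Let $Z' = V \times T$ and let $\varphi'$ be the projection. By \eqref{eq:estimate} the functions on $V$ are regular on $P'$, so there is a map $P' \to V \times T \times \A^1$. On the special fibre it is the iterated affine bundle over $Z'$. All of its fibres are thus affine spaces of the same dimension, and it is flat because its source and target are smooth. The same is then true of $B[P'] \to B$. Now combine Theorem \ref{thm:asanuma}, Proposition \ref{prop:invariance} and the last paragraph of Section \ref{sec:affine}.
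\end{proof}

\section{Attaching Cells}
\label{sec:cells}

Let $K$ be a finite $\FF_2$-acyclic complex. We may assume that it has a single vertex. We need the following refinement of Jones's construction \cite{Jon}.

\begin{lemm} \label{lemm:jones}
There are pointed finite $C_2$-complexes $L$ and $L'$ with the following properties.
\begin{enumerate}[(1)]
\item $L$ is non-equivariantly contractible, and its fixed set is homotopy equivalent to $K$. The complex $L'$ is equivariantly contractible.
\item Both are obtained from the same wedge of circles with trivial action, by coning off successively pointed equivariant maps $\alpha_i\colon S_i \to L_i$ and $\alpha_i'\colon S_i \to L_i'$. Here $S_i$ is a wedge of copies of $S^n$ or of $S^n \wedge C_{2+}$, for some $n \ge 1$.
\item There are non-equivariant pointed equivalences $\varepsilon_i\colon L_i \to L'_i$ and homotopies $\varepsilon_i\alpha_i \simeq \alpha'_i$, such that $\varepsilon_0 = \id$ and $\varepsilon_{i+1}$ is the induced map of cones.
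\end{enumerate}
\end{lemm}
\begin{proof}
The map $GL_r(\ZZ) \to GL_r(\FF_2)$ is surjective, and each element of $GL_r(\ZZ)$ is induced by a self-equivalence of a wedge of $r$ spheres. So we may change the bases of the mod $2$ cellular complex of $K$ at will. This complex is acyclic. We can therefore divide the $n$-cells into two sets $A_n$ and $B_n$, with $B_1$ empty, such that modulo $2$ the differential maps $B_{n+1}$ bijectively onto $A_n$. Then $K$ is built by attaching $A_1, B_2, A_2, B_3, \dots$ in turn.

Suppose that we have a contractible $C_2$-complex whose fixed set is the part of $K$ preceding $A_n$. We enlarge it in four moves. All cellular chains below are taken relative to this contractible complex.
\begin{enumerate}[(a)]
\item Attach the cells $a_j \in A_n$. The result is a wedge of $n$-spheres up to homotopy, and $C_2$ acts trivially on its $n$-th homotopy group.
\item Attach a free orbit of $(n+1)$-cells $c_j, \bar c_j$ along the $j$-th sphere. The result is a wedge of $(n+1)$-spheres, with basis $c_j - \bar c_j$.
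\item Attach the cells $b_j \in B_{n+1}$. Their attaching maps are now non-equivariantly null-homotopic, so we again have a wedge of $(n+1)$-spheres. Write $\partial b_j = a_j + 2\sum_l m_{lj}a_l$, and put
\[ y_j = b_j - c_j - \sum_l m_{lj}(c_l + \bar c_l). \]
Since $\bar y_j - y_j = c_j - \bar c_j$, the cycles $y_j, \bar y_j$ form a basis of $H_{n+1} = \pi_{n+1}$.
\item Attach free orbits of $(n+2)$-cells along the $y_j$. The result is contractible.
\end{enumerate}
This defines $L$. To define $L'$, apply the same procedure to the wedge of discs which has the same cells as $K$, in which $a_j$ is attached trivially and $b_j$ is attached to $a_j$ by the identity. Both $L'$ and its fixed set are contractible, so (1) holds. Statement (2) is clear, with move (a) for $n = 1$ giving the initial wedge of circles.

For (3), the attaching maps in moves (a), (b) and (c) correspond up to homotopy under the equivalence constructed so far. After move (c), the induced equivalence preserves the $c_j - \bar c_j$, and takes $y_j$ to $y'_j$ plus a combination of the $c_l - \bar c_l$. We may alter the homotopy chosen for $b_j$ by any such combination, since these are the elements of $\pi_{n+1}$ of the preceding stage. So we can arrange that $y_j \mapsto y'_j$. Then also $\bar y_j \mapsto \bar y'_j$, and the attaching maps in move (d) correspond.
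\end{proof}

Fix a quadratic extension $k'/k$ and an integer $w > \dim L + 1$. Put
\[ \KK = L^{tw} \wedge \Gm^{\wedge w}. \]
This motivic space becomes contractible over $k'$.

\begin{prop} \label{prop:three}
There are a pointed motivic space $J$ and stable towers $V^0, V^1, V^2$ over $k$, with equivalences
\[ V^0 \simeq J, \qquad V^1 \simeq J \vee \KK, \qquad V^2 \simeq J \vee (\KK \wedge \Gm), \]
such that the resulting equivalences $V^a_{k'} \simeq V^0_{k'}$ are induced by stable isomorphisms over $k'$.
\end{prop}
\begin{proof}
Put $\KK' = L'^{tw} \wedge \Gm^{\wedge w}$, which is contractible over $k$. Consider
\[ \LL^0 = \KK' \vee (\KK' \wedge \Gm), \qquad \LL^1 = \KK \vee (\KK' \wedge \Gm), \qquad \LL^2 = \KK' \vee (\KK \wedge \Gm). \]
By Lemma \ref{lemm:jones}, these are obtained from a common wedge of spheres $S^1 \wedge \Gm^{\wedge w}$ and $S^1 \wedge \Gm^{\wedge (w+1)}$ by coning off finitely many maps. At each stage the three maps have the same source $S \wedge \Gm$. Here $S$ is a wedge of spaces
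\begin{equation} \label{eq:spheres}
S^n \wedge \Gm^{\wedge b} \wedge (\Spec F)_+, \qquad 1 \le n < b \le w+1, \quad F \in \{k, k'\}.
\end{equation}
Over $k'$ the three sequences are compatibly equivalent, in the sense of Lemma \ref{lemm:jones}(3).

We first find a tower which has any given finite wedge of spaces \eqref{eq:spheres} as a wedge summand. Let $D \subset \A^1$ be a finite reduced subscheme, with many points having residue field $k$ and many having residue field $k'$. Let $U = \Gm^{w} \times \prod_{n=1}^{w} (\A^n \setminus 0) \subset \A^e$. The open subset
\[ \big((\A^1 \setminus D) \times \A^e\big) \cup (\A^1 \times U) \subset \A^{1+e} \]
is the join of $\A^1 \setminus D$ and $U$. By homotopy purity \cite{MV} it is equivalent to $D_+ \wedge \Gm \wedge \Sigma U$. Since $\A^n \setminus 0 \simeq S^{n-1} \wedge \Gm^{\wedge n}$, the splitting of $\Sigma U$ provides the required summands. The complement of this open subset has codimension two, so a step \eqref{eq:step} and a factor $\A^1$ turn it into a stable tower. We start with all three $V^a$ equal to this tower. One summand serves as the initial wedge of circles, and one copy of each $S$ is held in reserve.

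Suppose inductively that $V^a \simeq J_0 \vee S \vee \LL^a_i$, where $\LL_i^a$ is the current stage of $\LL^a$ and $J_0$ contains the remaining reserve. Suppose also that there are stable isomorphisms $V^a_{k'} \st V^0_{k'}$ inducing the identity on $J_0 \vee S$ and the given equivalences on $\LL^a_i$. Let $\alpha^a\colon S \wedge \Gm \to \LL^a_i$ be the next attaching map. Define
\[ \varphi^a\colon V^a \wedge \Gp \to V^a \]
to be the projection on $(J_0 \vee \LL^a_i) \wedge \Gp$, and the composite $S \wedge \Gp \to S \wedge \Gm \xrightarrow{\alpha^a} \LL^a_i$ on the remaining summand. By Corollary \ref{corr:naive} it is represented by a morphism $V^a \times \Gm \to V^a$ over $k$. Put $P^a = P(V^a, V^a, \varphi^a)$. By Proposition \ref{prop:type} and \eqref{eq:pushout},
\begin{align*}
P^a &\simeq (V^a \wedge \Gp) \amalg_{V^a \wedge \Gp} V^a \\
&\simeq J_0 \vee (S \wedge \Gp) \vee \big(\LL^a_i \amalg_{S \wedge \Gp} S\big)
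\simeq J_0 \vee (S \wedge \Gp) \vee \LL^a_{i+1}.
\end{align*}
These equivalences are natural in $\LL^a_i$, viewed as a space under $S \wedge \Gm$.

Over $k'$, the given homotopy between the attaching maps yields a homotopy between $\varphi^a$ and $\varphi^0$. The construction of $P$ commutes with field extension, so we may apply Proposition \ref{prop:invariance}(1) over $k'$. For $N \gg 0$ it gives stable isomorphisms $P^a_{k'} \st P^0_{k'}$. By naturality they induce the identity on $J_0 \vee (S \wedge \Gp)$ and the given equivalences on $\LL^a_{i+1}$. Replace each $P^a$ by a stable tower which is stably isomorphic to it over $k$. This completes the induction.
\end{proof}

\section{Main Theorems}
\label{sec:main}

\begin{thm} \label{thm:main}
Let $k$ be a field of characteristic zero, $k'/k$ a quadratic extension, and $K$ a finite $\FF_2$-acyclic complex. There is a smooth affine variety $X$ over $k$ with the following properties.
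\begin{enumerate}[(1)]
\item $X_{k'}$ is isomorphic to an affine space.
\item For every embedding $k \subset \RR$ which does not extend to $k'$, we have $X(\RR) \simeq K$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $J$ and $V^0, V^1, V^2$ be as in Proposition \ref{prop:three}. By Corollary \ref{corr:naive}, the inclusions of the summand $J$ are represented by morphisms $\iota_a\colon V^0 \to V^a$ for $a = 1, 2$.

By Lemma \ref{lemm:towers}(2) there are a torus $T = \Gm^c$, with $c \ge 1$, and an isomorphism $V^2 \times T \cong \A^e_q$. Let $B = \A^e \times \A^1$, with last coordinate $z$, and consider the function $s = qz$ on $B$. Over $s \neq 0$ it is a trivial family with fibre $V^2 \times T$. We shall replace the fibres $s = 1$ and $s = 2$.

\emph{Step 1. The first centre.}
Put $Z_1 = V^0 \times T$. Let $\varphi_1\colon Z_1 \times \Gm \to V^2$ be the projection to $V^0$ followed by $\iota_2$. By Proposition \ref{prop:three}, these data satisfy the hypothesis of Corollary \ref{corr:trivial} over $k'$.

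\emph{Step 2. The second centre.}
Let $Q = P(V^1, V^0, \iota_1)$, where $\iota_1$ is regarded as independent of the $\Gm$-coordinate. Denote the structure map of this family by $u\colon Q \to \A^1$. By Proposition \ref{prop:type},
\[ Q \simeq J \vee (\KK \wedge \Gp), \]
where the last factor records the value of $u$. Define $\psi\colon Q \wedge \Gp \to V^2$ to be the projection to $J$ on the first summand, and
\[ \KK \wedge \Gp \wedge \Gp \to \KK \wedge \Gm, \qquad \kappa \wedge u \wedge t \mapsto \kappa \wedge ut \]
on the second. We represent it by a morphism $Q \times \Gm \to V^2$.

Consider the function $1 - x_1 - \dots - x_c$ on $T$, and let $Z_2 = Q \times_{\A^1} T$ be the pullback of $Q$ along it. This is an affine open subset of $Q \times \A^{c-1}$, so it is a retract of an open subset of affine space. Let $\varphi_2\colon Z_2 \times \Gm \to V^2$ be induced by $\psi$.

Over $k'$, Corollary \ref{corr:trivial}(1) and Proposition \ref{prop:three} give a stable isomorphism $Q \st V^2 \times \A^1$ over $\A^1$ which induces the identity of $J$. It pulls back to a stable isomorphism $Z_2 \st V^2 \times T$ over $T$. Also $J \to Q$ is an equivalence over $k'$, and $\psi$ restricts to the projection on $J \times \Gm$. So these data too satisfy the hypothesis of Corollary \ref{corr:trivial} over $k'$.

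\emph{Step 3. The variety.}
Put $B_1 = B[P(V^2, Z_1, \varphi_1)]$, using the function $t = s - 1$. Over $s \neq 0, 1$ this is a trivial family with fibre $(V^2 \times \A^m) \times T$. Put
\[ B_2 = B_1[P(V^2 \times \A^m, Z_2, (\varphi_2, 0))], \]
using the function $t = s - 2$. By two applications of Corollary \ref{corr:trivial}(2), $B_2$ is stably isomorphic to affine space over $k'$. So $X = B_2 \times \A^n$ satisfies (1) for large $n$.

\emph{Step 4. The real points.}
Fix an embedding as in (2), and write $J$ also for the real realisation of $J$. Both $\KK$ and $\KK \wedge \Gm$ realise to $K$. The region $s < 1$ of $B(\RR)$ is contractible, as one sees by scaling $z$ to zero. The regions $1 < s < 2$ and $s > 2$ are equivalent to $(V^2 \times T)(\RR)$. By Lemma \ref{lemm:real}, $X(\RR)$ is the homotopy colimit of
\[ * \leftarrow Z_1(\RR) \to (V^2 \times T)(\RR) \leftarrow Z_2(\RR) \to (V^2 \times T)(\RR). \]
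Apart from the point, this diagram lies over $T(\RR)$, which is a union of $2^c$ open orthants. So $X(\RR)$ is a wedge, with one summand for each orthant.

Over an orthant, the first three terms are $* \leftarrow J \to J \vee K$, with pushout $K$. The corresponding summand is therefore the pushout of
\[ K \leftarrow Z \to J \vee K, \]
where $Z$ is the part of $Z_2(\RR)$ over the orthant. The left hand map is $\psi(-, t)$ for $t < 0$ followed by collapsing $J$, and the right hand map is $\psi(-, t)$ for $t > 0$.

We have $Q(\RR) \simeq J \vee K_+ \vee K_-$, where $K_\pm$ is the copy of $K$ lying over $\pm u > 0$. On $K_\pm$ the map $\psi(-, t)$ is an equivalence onto $K$ if $ut < 0$, and is constant if $ut > 0$. There are now two cases.

If the orthant is not the one where all $x_i$ are negative, the hyperplane $\sum x_i = 1$ meets it. The sets $u < 0$, $u = 0$ and $u > 0$ in the orthant are non-empty and convex. So $Z \to Q(\RR)$ is an equivalence over each of them, and hence is an equivalence. Our diagram is then the wedge of the three diagrams
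\[ (* \leftarrow J \to J), \qquad (K \leftarrow K_+ \to *), \qquad (* \leftarrow K_- \to K), \]
and its pushout is contractible.

On the remaining orthant we have $u > 0$, so $Z \simeq J \vee K_+$. The first two diagrams are as before, and the third becomes $* \leftarrow * \to K$. The pushout is $K$. This proves (2).
\end{proof}

\begin{corr} \label{corr:iff}
The homotopy types of real loci of real forms of affine spaces are precisely those of the finite $\FF_2$-acyclic complexes. Each of them is realised by a form defined over $\QQ$ and split by $\QQ(i)$.
\end{corr}
\begin{proof}
Let $X$ be a real form of $\A^n$. The set $X(\RR)$ is semi-algebraic, so it has the homotopy type of a finite complex. It is the fixed set of a smooth involution of $\CC^n$, so it is $\FF_2$-acyclic by Smith's theorem \cite[Chapter III]{Bre}. The converse is Theorem \ref{thm:main} with $k = \QQ$ and $k' = \QQ(i)$.
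\end{proof}

\section{Application 1: Fundamental Groups}
\label{sec:app1}

\begin{corr} \label{corr:pi1}
A group $\pi$ is the fundamental group of the real locus of a real form of affine space if and only if it is finitely presented and $H_1(\pi, \FF_2) = H_2(\pi, \FF_2) = 0$.
\end{corr}
\begin{proof}
For a connected complex $K$ with fundamental group $\pi$, there is Hopf's exact sequence
\[ \pi_2(K) \otimes \FF_2 \to H_2(K, \FF_2) \to H_2(\pi, \FF_2) \to 0. \]
Together with Corollary \ref{corr:iff} it shows that the conditions are necessary. Conversely, assume that they hold, and let $K$ be a finite presentation complex of $\pi$. Then $H_2(K, \FF_2)$ has a basis of spherical classes. Attaching $3$-cells along them gives a finite $\FF_2$-acyclic complex with fundamental group $\pi$.
\end{proof}

For example, every finite group of odd order occurs, and so does every finitely presented superperfect group. An $\A^1$-contractible variety has contractible real points. So whenever $K$ is not contractible, the form $X$ is not even $\A^1$-weakly equivalent to affine space.

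\section{Application 2: The Minus Part and Real Places}
\label{sec:app2}

We return to the stable category. The following is the form in which we use \cite[Sections 9--11]{Bac}: an object of $\SH(\RR)[1/2]$ on which $h = 1 + \langle -1 \rangle$ vanishes is $\rho$-local, and real realisation identifies $\SH(\RR)[1/2, \rho^{-1}]$ with classical spectra on which $2$ is invertible.

\begin{corr}
If $X$ is a real form of affine space, pointed by a real point, then $\Sigma^\infty X[1/2]$ is a compact torsion object of $\SH(\RR)[1/2, \rho^{-1}]$. Conversely, every compact torsion object of this category is a shift of one of this form.
\end{corr}
\begin{proof}
The element $h$ is the Euler characteristic of $\Spec \CC$, so it factors through $\Sigma^\infty (\Spec \CC)_+$. It therefore vanishes on any object whose base change to $\CC$ is zero. Thus $\Sigma^\infty X[1/2]$ is $\rho$-local and corresponds to $\Sigma^\infty X(\RR)$, which is a finite spectrum with homology of odd order. Conversely, the compact torsion objects correspond to the finite spectra with homology of odd order. Each of these is a shift of the suspension spectrum of a finite $\FF_2$-acyclic complex, and Corollary \ref{corr:iff} applies.
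\end{proof}

Over a number field, Bachmann's theorem splits the $\rho$-inverted category as a product indexed by the real places. Forms of affine space show the same independence.

\begin{corr}
Let $k$ be a number field with real embeddings $v_1, \dots, v_r$, and let $K_1, \dots, K_r$ be finite $\FF_2$-acyclic complexes. There is a form $X$ of affine space over $k$ whose real locus at $v_i$ is homotopy equivalent to $K_i$, for every $i$.
\end{corr}
\begin{proof}
By weak approximation, choose $d_i \in k$ which is negative at $v_i$ and positive at the other real embeddings. Let $X_i$ be given by Theorem \ref{thm:main} for $K_i$ and $k' = k(\sqrt{d_i})$. For $j \neq i$ the embedding $v_j$ extends to $k'$, so $X_i$ becomes a real affine space there. Take $X = X_1 \times \dots \times X_r$.
\end{proof}

\end{document}
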